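\documentclass[a4paper,leqno,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\qm}{\mathbf{q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
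\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Cstar}{\ensuremath{\mathrm{C}^*}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\id}{\mathrm{id}}

\title{The centre of Hecke von Neumann algebras of indefinite type and simplicity of Hecke \Cstar-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract}.
We prove that every multiparameter Hecke von Neumann algebra of an irreducible, non-spherical and non-affine Coxeter system of finite rank is the direct sum of one ${\rm II}_1$ factor and a finite dimensional algebra. For parameters in $(0,1]$, it is a factor exactly when the weighted growth series diverges. The dimension of its centre is at most the number of conjugacy classes of elements of finite order, and this bound is attained. The corresponding statements hold for the $\ell^r$-convolution algebras. This removes the right-angled hypothesis from a theorem of Raum and Skalski. As an application we decompose the quasi-regular representation on the chambers of a building of indefinite type. We also determine the parameters for which the reduced Hecke \Cstar-algebra is simple, and show that they are exactly those for which it has a unique tracial state.

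\section{Introduction}

The Hecke algebra $\CC_\qm[W]$ of a Coxeter system $(W,S)$ acts on $\ell^2(W)$ by a deformation of the regular representation. Its weak closure $\cN_\qm(W)$ is the algebra over which the weighted $\mathrm L^2$-cohomology of $W$ is defined \cite{Dym06,DDJO07}. If a closed group of automorphisms acts strongly transitively on a locally finite building of type $(W,S)$, then such an algebra is also the commutant of its representation on the set of chambers. Both interpretations lead to the problem of finding the centre of $\cN_\qm(W)$. Products of Coxeter systems give tensor products, so one may assume that $(W,S)$ is irreducible. In spherical type the algebra is finite dimensional, and in affine type Bernstein's theorem provides an infinite dimensional centre. We say that $(W,S)$ is of \emph{indefinite type} if it is irreducible and neither spherical nor affine. The set $S$ is always finite.

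In indefinite type the centre has so far been determined for right-angled systems. Garncarek settled the case of a single parameter \cite{Gar16}. Raum and Skalski treated all multiparameters, together with the analogous algebras $\cN^r_\qm(W)$ on $\ell^r(W)$, and found a factor plus one-dimensional summands \cite[Theorem~A]{RS}. Both proofs solve recurrence relations on double cosets of infinite dihedral parabolic subgroups, which a general Coxeter group need not have. Marquis and Raum later proved that the uncompleted algebra $\CC_\qm[W]$ has trivial centre in every indefinite type, and suggested that the von Neumann algebra should decompose much as in the right-angled case \cite{MR}. Our main result confirms this.

By the usual parameter reduction it suffices to consider $\qm\in(0,1]^S$. Let $(T_w)_{w\in W}$ be the normalised basis of $\CC_\qm[W]$. For $r\in[1,\infty)$, let $\Delta_r$ be the set of equivalence classes of finite dimensional irreducible $*$-representations $(\pi,V_\pi)$ of $\CC_\qm[W]$ such that
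\[
\sum_{w\in W}\|\pi(T_w)\|^r<\infty .
\]
We call the elements of $\Delta_2$ the \emph{discrete series}. Let $\kappa(W)$ be the number of conjugacy classes of elements of finite order in $W$, which is finite.

\begin{introtheorem}\label{thm:A}
Let $(W,S)$ be a Coxeter system of indefinite type, let $\qm\in(0,1]^S$ be a deformation parameter and let $r\in(1,\infty)$. Put $\tilde r=\min\{r,r'\}$, where $\frac1r+\frac1{r'}=1$. Then $\Delta_{\tilde r}$ has at most $\kappa(W)-1$ elements and
\[
\cN^r_\qm(W)\cong M\oplus\bigoplus_{\pi\in\Delta_{\tilde r}}\End(V_\pi),
\]
where $M$ is infinite dimensional and has trivial centre. For $r=2$ it is a ${\rm II}_1$ factor. The algebra $\cN_\qm^r(W)$ has trivial centre if and only if $\sum_{w\in W}q_w^{\tilde r/2}=\infty$.
\end{introtheorem}

For right-angled systems all elements of $\Delta_{\tilde r}$ are one-dimensional, and one recovers the theorem of Raum and Skalski with an independent proof (Remark~\ref{rem:right-angled}). In general, matrix summands of arbitrarily large size occur, and the bound $\kappa(W)-1$ can be attained (Example~\ref{ex:sharp}). The theorem characterises these summands by a summability condition. We do not give an explicit list of them for every $W$ and $\qm$.

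The passage from Hecke algebras to groups acting on buildings in \cite[Corollary~B]{RS} now applies in every indefinite type. It covers, for instance, the geometric completions of Kac--Moody groups of indefinite type over finite fields.

\begin{introcorollary}\label{cor:B}
Let $X$ be a locally finite thick building of indefinite type $(W,S)$ whose panels of type $s$ lie in $d_s+1$ chambers, and put $q_s=d_s^{-1}$. Let $G\leq\Aut(X)$ be closed, type preserving and strongly transitive, with chamber stabiliser $B$. Then the representation of $G$ on $\ell^2(G/B)$ decomposes as
\[
\lambda_{G,B}\cong\rho\oplus\bigoplus_{\pi\in\Delta_2}\rho_\pi^{\oplus\dim V_\pi}.
\]
Here $\rho$ is a factor representation of type ${\rm II}_\infty$, and the finitely many $\rho_\pi$ are irreducible, infinite dimensional and pairwise inequivalent. In particular, $\lambda_{G,B}$ is a factor representation if and only if $\sum_{w\in W}q_w=\infty$.
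\end{introcorollary}

The estimates behind Theorem~\ref{thm:A} hold in operator norm, so they also apply to the reduced Hecke \Cstar-algebra $\Cstar_{\mathrm{red},\qm}(W)$. Caspers, Klisse and Larsen proved simplicity and uniqueness of the trace for right-angled systems and a range of parameters, and raised the general question \cite[Question~5.13]{CKL21}. Klisse characterised simplicity in the right-angled case \cite{KliS}. We answer both questions in all indefinite types.

\begin{introtheorem}\label{thm:C}
Let $(W,S)$ be a Coxeter system of indefinite type and let $\qm\in(0,1]^S$ be a deformation parameter. The following statements are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Cstar_{\mathrm{red},\qm}(W)$ is simple.
\item $\Cstar_{\mathrm{red},\qm}(W)$ has a unique tracial state.
\item $\limsup_k\bigl(\sum_{|w|=k}q_w\bigr)^{1/k}>1$, that is, $\qm$ lies outside the closure of the region of convergence of the growth series.
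\end{enumerate}
\end{introtheorem}

Our method is a non-unitary form of Powers' averaging \cite{Pow75}. As in Klisse's work \cite{KliB,KliS}, we write Hecke operators in terms of translations and projections onto half-spaces. We find $g_1,g_2\in W$ such that the iterates of $x\mapsto\frac12\sum_iT_{g_i}^*xT_{g_i}$ converge to a map of rank one, whose range is spanned by a positive element $h$. The central support of $h$ gives the factor $M$. A second estimate bounds $\sum_{|w|=k}T_w^*T_w$ modulo the ideal generated by $h$, and forces the complement of $M$ to be atomic. To count the atoms we adapt the Euler--Poincar\'e argument that Opdam and Solleveld gave for affine Hecke algebras \cite{OS09}, with the Davis complex in place of the Euclidean apartment.

Section~\ref{sec:prelim} fixes notation and recalls the facts we use. Theorem~\ref{thm:A} and Corollary~\ref{cor:B} are proved in Section~\ref{sec:factoriality}, and Theorem~\ref{thm:C} in Section~\ref{sec:simplicity}.

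\section{Preliminaries}\label{sec:prelim}

\subsection{Coxeter systems and their walls}

We write $|w|$ for the word length and $d(u,v)=|u^{-1}v|$. An element $u$ is a \emph{prefix} of $w$ if $|w|=|u|+|u^{-1}w|$. For $J\subset S$ put $W_J=\langle J\rangle$, and call $J$ \emph{spherical} if $W_J$ is finite. A system of indefinite type has $|S|\geq3$.

The \emph{half-spaces} of $W$ are the left translates of the sets $D_s=\{w\mid |sw|<|w|\}$, $s\in S$. A \emph{wall} is a pair $\{K,K^c\}$ of complementary half-spaces, called its sides. They are exchanged by a unique reflection. A wall \emph{cuts} a subset of $W$ if both sides meet that subset. Two walls \emph{cross} if one of them cuts both sides of the other.

Let $\Phi\subset\RR^S$ be the root system of the geometric representation, with simple roots $\alpha_s$ and invariant form $(\alpha_s,\alpha_t)=-\cos(\pi/m_{st})$. There is an equivariant bijection $\alpha\mapsto K(\alpha)$ from roots to half-spaces with $K(\alpha_s)=D_s$ and $K(-\alpha)=K(\alpha)^c$. We use the following standard facts. See \cite{Hum90,Dav08}, and for \ref{W2} see \cite{BH93}, \cite[Chapter~4]{BB05} and \cite{Kra09}.
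\begin{enumerate}[label=(W\arabic*)]
\item\label{W1} The distance $d(u,v)$ is the number of walls separating $u$ from $v$, and half-spaces are convex. If $u,v$ lie on the same side of the wall of a reflection $t$, then $d(tu,v)>d(u,v)$.
\item\label{W2} The walls of $\alpha,\beta\in\Phi$ cross if and only if $|(\alpha,\beta)|<1$. If $(\alpha,\beta)\geq1$, then one of $K(\alpha)$, $K(\beta)$ contains the other. On pairs of roots, the form takes only finitely many values in $(-1,1)$.
\item\label{W3} Every finite subgroup is conjugate into some $W_J$ with $J$ spherical. The walls of the reflections in $W_J$ divide $W$ into regions which $W_J$ permutes simply transitively. If $D_s\cap D_t\neq\emptyset$, then $\{s,t\}$ is spherical.
\item\label{W4} The geometric representation embeds $W$ as a discrete subgroup of $\mathrm{GL}(\RR^S)$. In indefinite type the form is not positive semidefinite.
\end{enumerate}
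If $n(u,v)$ denotes the number of half-spaces containing $u$ and $v$ but not $e$, then \ref{W1} gives
\begin{equation}\label{eq:gromov}
|u^{-1}v|=|u|+|v|-2n(u,v).
\end{equation}

\subsection{Hecke algebras and their discrete series}

A \emph{deformation parameter} is a tuple $\qm\in\RR_{>0}^S$ with $q_s=q_t$ whenever $s$ and $t$ are conjugate. Put $p_s=q_s^{1/2}-q_s^{-1/2}$. Let $\lambda$ be the action of $W$ on $\CC^W$ by left translations, and let $P_X$ be multiplication by the indicator function of $X\subset W$. The Hecke algebra $\cH=\CC_\qm[W]$ is generated by the operators
\begin{equation}\label{eq:Ts}
T_s=\lambda(s)+p_sP_{D_s},\qquad s\in S.
\end{equation}
We recall its basic properties from \cite[Chapter~19]{Dav08} and \cite[Section~2.3]{RS}. Each $T_s$ has a real symmetric matrix and satisfies $(T_s-q_s^{1/2})(T_s+q_s^{-1/2})=0$, so it is invertible. For a reduced expression $w=s_1\dotsm s_n$, the products $T_w=T_{s_1}\dotsm T_{s_n}$ and $q_w=q_{s_1}\dotsm q_{s_n}$ depend only on $w$. The $T_w$ form a basis of $\cH$, with $T_w\delta_e=\delta_w$ and $T_w^*=T_{w^{-1}}$. Right multiplication in $\cH$ extends to a right action on $\CC^W$, in which the generators again have real symmetric matrices. The two actions commute and are bounded on every $\ell^r(W)$.

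The algebra $\cN_\qm^r(W)$ is the bicommutant of the left action in $\mathcal B(\ell^r(W))$. We write $\cN=\cN_\qm(W)=\cN_\qm^2(W)$, and $\cA=\Cstar_{\mathrm{red},\qm}(W)$ for the norm closure of $\cH$ in $\cN$. The vector $\delta_e$ defines a faithful normal tracial state $\tau$ on $\cN$, with $\mathrm L^2(\cN,\tau)=\ell^2(W)$. Inverting $q_s$ on a conjugacy class of generators changes these algebras only by conjugation with a diagonal matrix of signs. We therefore assume $\qm\in(0,1]^S$ from now on.

Let $(\pi,V_\pi)$ be a finite dimensional irreducible $*$-representation of $\cH$. Every $\zeta\in\CC^W$ satisfies $\zeta_w=(T_w^*\zeta)_e$. Hence the left module maps $V_\pi\to\CC^W$ are exactly the maps $\xi\mapsto(\langle\xi,\pi(T_w)\eta\rangle)_{w\in W}$ with $\eta\in V_\pi$. Let $E_\pi$ be the sum of their images. This space is finite dimensional, and $E_\pi\subset\ell^r(W)$ if and only if $\pi\in\Delta_r$.

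\begin{lemma}\label{lem:discrete}
\begin{enumerate}[label=\textup{(\roman*)}]
\item For $\pi\in\Delta_2$, the orthogonal projection $z_\pi$ onto $E_\pi$ is central in $\cN$, and $z_\pi\cN\cong\End(V_\pi)$. Every direct summand of $\cN$ that is a full matrix algebra arises in this way.
\item For $\pi\in\Delta_2$, the sequence $b_k=\sum_{|w|=k}\|\pi(T_w)\|^2$ decays exponentially.
\item The set $\Delta_r$ is non-empty if and only if $\sum_wq_w^{r/2}<\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The space $E_\pi$ is the $\pi$-isotypic part of $\ell^2(W)$, so it is invariant under $\cN$ and $\cN'$. This gives the first assertion. Conversely, if $z$ is a central projection and $z\cN$ is a full matrix algebra, then $\sum_w\|zT_w\delta_e\|^2=\dim z\ell^2(W)<\infty$. So $x\mapsto zx$ defines an element $\pi$ of $\Delta_2$, and $z=z_\pi$.

(ii) We have $b_{k+l}\leq b_kb_l$ and $b_k\to0$.

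(iii) The eigenvalues of the self-adjoint operator $\pi(T_s)$ have modulus at least $q_s^{1/2}$. Hence $\|\pi(T_w)\|\geq q_w^{1/2}$ for every $\pi$, with equality for the character $T_s\mapsto q_s^{1/2}$.
\end{proof}

\subsection{The Davis complex}

Let $\cF_k$ be the set of flags $\sigma=(J_0\subsetneq\dots\subsetneq J_k)$ of spherical subsets of $S$, where $J_0=\emptyset$ is allowed. Put $W_\sigma=W_{J_0}$. Let $W^\sigma$ be the set of shortest representatives of $W/W_\sigma$, and let $\cH_\sigma$ be the finite dimensional \Cstar-algebra spanned by $T_w$, $w\in W_\sigma$.

The \emph{Davis complex} $\Sigma$ is the geometric realisation of the poset of cosets $wW_J$ with $J$ spherical. Its $k$-simplices $wW_{J_0}\subset\dots\subset wW_{J_k}$ are indexed by the pairs $(w,\sigma)$ with $\sigma\in\cF_k$ and $w\in W^\sigma$. We identify $w\in W$ with the vertex $\{w\}$. By Moussong's theorem, $\Sigma$ has a CAT(0) metric $d_\Sigma$ for which $W$ acts properly and cocompactly by isometries. The fixed set of a reflection divides $\Sigma$ into two closed convex subcomplexes, which contain the two sides of its wall. See \cite[Chapters~7 and~12]{Dav08}.

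\section{Factoriality}\label{sec:factoriality}

From now on $(W,S)$ is of indefinite type. Section~\ref{sec:comb} constructs a ping-pong configuration in $W$ along which word lengths add up exactly. Section~\ref{sec:analytic} uses it to split $\cN$ into a ${\rm II}_1$ factor and an atomic part, and Section~\ref{sec:homological} bounds the number of atoms. The letter $C$ denotes positive constants that may change from line to line. They depend only on $(W,S)$, on $\qm$ and on the objects that have been fixed.

\subsection{Combinatorial aspects: strongly separated half-spaces}\label{sec:comb}

Two disjoint half-spaces are \emph{strongly separated} if no wall cuts both of them. This notion comes from the theory of cube complexes \cite{BC12,CS11}, and the ends considered below correspond to the regular points of \cite{Fer18}. Lemmas~\ref{lem:finite}--\ref{lem:ends} are versions of known facts from rank one geometry, see also \cite{CF10,MWY}. We give direct proofs in the form we need.

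\begin{lemma}\label{lem:finite}
If $K,K'$ are strongly separated, then only finitely many half-spaces not containing $e$ meet both $K$ and $K'$.
\end{lemma}
\begin{proof}
Fix $x\in K$ and $x'\in K'$. A half-space meeting both $K$ and $K'$ contains $x$ or $x'$, since otherwise its wall would cut both. At most $|x|+|x'|$ such half-spaces miss $e$.
\end{proof}

\begin{lemma}\label{lem:chain}
There is a strictly decreasing sequence $(K_n)_{n\in\ZZ}$ of half-spaces in a single $W$-orbit such that $K_{n+1}$ and $K_n^c$ are strongly separated for all $n$.
\end{lemma}
\begin{proof}
Call a pair of roots \emph{hyperbolic} if $|(\alpha,\beta)|>1$. We first show that such pairs exist. By \ref{W4} and the Perron--Frobenius theorem, there is $v=\sum_sc_s\alpha_s$ with $c_s>0$ and $(v,\alpha_s)<0$ for all $s$. If there were no hyperbolic pair, then $|(v,\beta)|\leq\sum_sc_s$ for all $\beta\in\Phi$. The coefficients of a root all have the same sign, so $\Phi$ would be bounded. Then $W$ would be bounded and discrete, hence finite.

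Let $\alpha,\beta$ be a hyperbolic pair and let $E$ be the plane it spans. The form is non-degenerate on $E$. The product $a$ of the two reflections fixes $E^\perp$ pointwise. On $E$ it has determinant $1$ and trace $4(\alpha,\beta)^2-2>2$, so it has distinct positive eigenvalues $\theta^{\pm1}$ with isotropic eigenvectors. Thus $\alpha=e_++e_-$ for a basis $e_\pm$ of $E$ consisting of eigenvectors, and
\begin{equation}\label{eq:sequence}
(a^n\alpha,\delta)=\theta^n(e_+,\delta)+\theta^{-n}(e_-,\delta)\qquad\text{for }\delta\in\Phi,\ n\in\ZZ.
\end{equation}
In particular $(a\alpha,\alpha)=\frac12(\theta+\theta^{-1})>1$. By \ref{W2}, after possibly inverting $a$, the half-spaces $H_n=K(a^n\alpha)$ are strictly decreasing. Their union is $W$ and their intersection is empty, since only finitely many walls separate two given elements. We claim that there is $m\geq1$ such that, for all $n\in\ZZ$ and $\delta\in\Phi$,
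\begin{equation}\label{eq:perp}
\text{if the wall of $\delta$ cuts both $H_n^c$ and $H_{n+m}$, then $\delta\in E^\perp$.}
\end{equation}
We may assume $n=0$. The wall of $\delta$ then crosses the walls of $H_0,\dots,H_m$. So the terms of \eqref{eq:sequence} with indices $0,\dots,m$ lie in the finite set $F$ of values from \ref{W2}. A sequence $c_+\theta^n+c_-\theta^{-n}$, $n\geq0$, is determined by its first two terms, and takes infinitely many values unless $c_+=c_-=0$. We can thus choose $m$ so that every non-zero sequence of this form has a term outside $F$ with index at most $m$. This proves \eqref{eq:perp}.

Now choose the hyperbolic pair so that the span of $\Phi\cap E^\perp$ has minimal dimension. We show that $\Phi\cap E^\perp=\emptyset$. The lemma then follows from \eqref{eq:perp} with $K_n=H_{mn}$.

Suppose that $\zeta\in\Phi\cap E^\perp$. Consider the graph on $\Phi$ in which non-orthogonal roots are adjacent. It is connected, because $(W,S)$ is irreducible. If $\beta_0,\beta_1,\beta_2,\beta_3$ were a geodesic in this graph, the root $\beta_2-2(\beta_1,\beta_2)\beta_1$ would be adjacent to both $\beta_0$ and $\beta_3$, which is absurd. So the diameter is at most two, and some root $\delta$ is orthogonal to neither $\alpha$ nor $\zeta$.

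The sequence \eqref{eq:sequence} for this $\delta$ is unbounded. Replacing $(\alpha,a)$ by $(-\alpha,a^{-1})$ if necessary, we may assume that $|(a^n\alpha,\delta)|\to\infty$ as $n\to-\infty$. For sufficiently negative $n$, the pair $a^n\alpha,\delta$ is hyperbolic, and the wall of $\delta$ cuts $H_{n+m}$ without crossing the wall of $H_{n+m}$. It therefore does not cut $H_{n+m}^c$, so one of its sides is contained in $H_{n+m}$. The wall of a root orthogonal to both $a^n\alpha$ and $\delta$ crosses the walls of these two roots, hence cuts both $H_n^c$ and $H_{n+m}$. By \eqref{eq:perp},
\[
\Phi\cap\{a^n\alpha,\delta\}^\perp\subset\Phi\cap E^\perp\cap\delta^\perp .
\]
Since $\zeta\notin\delta^\perp$, this contradicts minimality.
\end{proof}

A \emph{chain} is a strictly decreasing sequence $(K_n)_{n\geq0}$ of half-spaces such that $K_{n+1}$ and $K_n^c$ are strongly separated for all $n$. Its intersection is empty. So any given wall cuts $K_n^c$ for large $n$, and then does not cut $K_{n+1}$. The \emph{end} of the chain is the set of all half-spaces that contain some $K_n$. It contains exactly one side of every wall, and any two of its members intersect. Two chains $(K_n)$ and $(K_n')$ have different ends if and only if $K_n\cap K_n'=\emptyset$ for large $n$. In that case $K_n$ and $K_n'$ are eventually strongly separated.

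\begin{lemma}\label{lem:ends}
An element $g\in W\setminus\{e\}$ fixes at most two ends, and none if it has finite order.
\end{lemma}
\begin{proof}
If $g$ has finite order, we may assume that $g\in W_J$ with $J$ spherical. Let $(K_n)$ be a chain. For large $n$ no wall of $W_J$ cuts $K_n$, so $gK_n\cap K_n=\emptyset$ by \ref{W3}. Thus $g$ fixes no end.

Suppose that $g$ fixes three different ends. Let $\cM$ be the set of half-spaces belonging to at least two of them. It is $g$-invariant and contains one side of every wall. By Lemma~\ref{lem:finite}, the set $\cM_0=\{K\in\cM\mid e\notin K\}$ is finite. Every wall separating $e$ from $g^n$ has a side in $\cM_0\cup g^n\cM_0$. Hence $|g^n|\leq2|\cM_0|$ for all $n$, and $g$ has finite order. This contradicts the first paragraph.
\end{proof}

\begin{proposition}\label{prop:pingpong}
There are disjoint half-spaces $A_+,A_-$ not containing $e$, elements $g_1,g_2\in W$ and $L\in\NN$ with the following properties.
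\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{Pa} Every half-space meeting both $A_+$ and $A_-$ contains $e$. In particular, $A_+$ and $A_-$ are strongly separated, and $|v^{-1}x|=|v|+|x|$ for all $v\in A_+$, $x\in A_-$.
\item\label{Pb} We have $g_iA_-^c\subset A_+$ and $g_i^{-1}A_+^c\subset A_-$ for $i=1,2$. Moreover $g_1A_+\cap g_2A_+=\emptyset$ and $g_1^{-1}A_-\cap g_2^{-1}A_-=\emptyset$.
\item\label{Pc} For all $w\in W$ and $k\in\NN$, at most $L$ elements $v\in A_+$ of length $k$ satisfy $w\in v^{-1}A_-$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $(K_n)_{n\in\ZZ}$ from Lemma~\ref{lem:chain} and put $A_+=K_2$ and $A_-=K_{-1}^c$. Choose a geodesic from some $a_-\in A_-$ to some $a_+\in A_+$. Each edge crosses only one wall, so the geodesic has a vertex in $K_0\setminus K_1$. Translating everything, we may assume that this vertex is $e$.

(a) Suppose that a half-space $K$ meets $A_+$ and $A_-$ and that $e\notin K$. By convexity, $K$ misses $a_+$ or $a_-$. In the first case its wall cuts $K_2$. It also cuts $K_1^c$, which contains $e$ and $A_-$. In the second case its wall similarly cuts $K_{-1}^c$ and $K_0$. Both cases contradict strong separation. The length formula follows from \eqref{eq:gromov}.

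(b) Let $\cU_+$ and $\cU_-$ be the ends of $(K_n)_{n\geq0}$ and $(K_{-n}^c)_{n\geq0}$. We claim that $s\cU_+\notin\{\cU_+,\cU_-\}$ for some $s\in S$. Otherwise $s\cU_+=\cU_-$ for all $s$, by Lemma~\ref{lem:ends}. As $sD_s^c=D_s$, every $D_s$ then belongs to $\cU_+$ or to $\cU_-$. Since $|S|\geq3$, there are $s\neq t$ such that $D_s$ and $D_t$ belong to the same end, and hence intersect. By \ref{W3}, $st$ has finite order. But $st$ fixes $\cU_+$, contradicting Lemma~\ref{lem:ends}.

For this $s$ and large $n$, the half-spaces $K_n$, $K_{-n}^c$ and $sK_n$ are pairwise disjoint. The orbit $\cO$ of $K_0$ is closed under complements. So one member of $\cO$, namely $K_n^c$, contains two disjoint members of $\cO$, and therefore every member does. Choose disjoint $A_{\pm,1},A_{\pm,2}\in\cO$ inside $A_\pm$, and choose $g_i\in W$ with $g_iA_{-,i}^c=A_{+,i}$. Then also $g_i^{-1}A_{+,i}^c=A_{-,i}$, and (b) follows.

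(c) By Lemma~\ref{lem:finite}, there is $L_0$ such that $n(y,v)\leq L_0$ for all $y\in K_1^c$, $v\in A_+$, and $n(y,x)\leq L_0$ for all $y\in K_0$, $x\in A_-$. Suppose that $w=v^{-1}x=\tilde v^{-1}\tilde x$, where $v,\tilde v\in A_+$ have length $k$ and $x,\tilde x\in A_-$. By (a) we have $|x|=|\tilde x|$. The element $y=v\tilde v^{-1}=x\tilde x^{-1}$ satisfies $|y^{-1}v|=|v|$ and $|y^{-1}x|=|x|$. So \eqref{eq:gromov} gives $|y|=2n(y,v)=2n(y,x)$. As $W=K_1^c\cup K_0$, we obtain $|y|\leq2L_0$. We can take for $L$ the number of elements of length at most $2L_0$.
\end{proof}

\subsection{Analytic aspects: averaging with Hecke operators}\label{sec:analytic}

Fix the data of Proposition~\ref{prop:pingpong}. Write $P_\pm=P_{A_\pm}$, and put $l=\max\{|g_1|,|g_2|\}$ and $N=2l+1$. Let $\cG_n$ be the set of products $g_{i_1}\dotsm g_{i_n}$. By \ref{Pb}, different index sequences give disjoint sets $uA_+$, and also disjoint sets $u^{-1}A_-$. In particular $|\cG_n|=2^n$. For $n\geq1$, every $u\in\cG_n$ satisfies $u\in A_+$ and $u^{-1}\in A_-$. By \ref{Pa}, lengths add up in these products, so that $T_u=T_{g_{i_1}}\dotsm T_{g_{i_n}}$. Property \ref{Pa} also gives
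\begin{equation}\label{eq:shift}
T_uP_+=\lambda(u)P_+\quad\text{if }u^{-1}\in A_-,\qquad\qquad P_-T_v=P_-\lambda(v)\quad\text{if }v\in A_+.
\end{equation}
The next lemma shows that, after a bounded number of steps, the Hecke operators have the ping-pong property of the translations.

\begin{lemma}\label{lem:lock}
For all $u\in\cG_N$ we have $(1-P_+)T_u(1-P_-)=0$.
\end{lemma}
\begin{proof}
We show that $T_u^*\delta_v$ is supported in $A_-$ for every $v\notin A_+$. Write $u=g_iu'$ with $u'\in\cG_{N-1}\subset A_+$. Since $g_i^{-1}v\in A_-$, we have
\begin{equation}\label{eq:deficit}
d(u,v)=|u'|+|g_i^{-1}v|\geq|u|+|v|-2l.
\end{equation}
Take a reduced expression $u=s_1\dotsm s_n$ made of $N$ blocks, each representing $g_1$ or $g_2$. By \eqref{eq:Ts}, every element in the support of $T_{s_n}\dotsm T_{s_1}\delta_v$ is the last term of a sequence $v=v_0,v_1,\dots,v_n$ in which either $v_j=s_jv_{j-1}$, or $v_j=v_{j-1}\in D_{s_j}$.

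Put $u_j=s_{j+1}\dotsm s_n$, so that $u_j=s_ju_{j-1}$ and $u_{j-1}\in D_{s_j}$. In a step of the first kind, $d(u_j,v_j)=d(u_{j-1},v_{j-1})$. In a step of the second kind, $d(u_j,v_j)>d(u_{j-1},v_{j-1})$ by \ref{W1}. Hence $|v_n|\geq d(u,v)$. By \eqref{eq:deficit}, at most $2l$ steps fail to increase the length of $v_j$.

There is thus a block, representing some $g\in\{g_1,g_2\}$, in which every step increases the length. It leads from some $w$ to $g^{-1}w$, with $n(g,w)=0$. The half-space $A_+$ contains $g$ but not $e$, so $w\notin A_+$ and hence $g^{-1}w\in A_-$. By \ref{Pa} and \ref{Pb}, every later block consists of increasing steps and ends in $A_-$. So $v_n\in A_-$.
\end{proof}

Define completely positive maps on $\mathcal B(\ell^2(W))$ by
\[
\Theta_+(x)=\frac12\sum_{i=1}^2T_{g_i}^*xT_{g_i},\qquad\Theta_-(x)=\frac12\sum_{i=1}^2T_{g_i}xT_{g_i}^*.
\]
Their $n$-th powers are the corresponding averages over $\cG_n$. The maps need not be unital, so even the boundedness of their powers requires proof.

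\begin{theorem}\label{thm:average}
There are positive elements $h_\pm\in\cA$ with $\tau(h_\pm)=1$ and states $\psi_\pm$ on $\cA$ such that
\[
\|\Theta_\pm^n(x)-\psi_\pm(x)h_\pm\|\longrightarrow0\qquad\text{for all }x\in\cA.
\]
\end{theorem}
\begin{proof}
We only use \ref{Pa} and \ref{Pb}, which are preserved when $A_+$ and $A_-$ are exchanged and the $g_i$ are inverted. So it suffices to treat $\Theta=\Theta_+$. Write $P=P_+$.

\smallskip\noindent\textbf{Step 1}. \emph{The sequence $\Theta^n(1)$ converges.}
Lemma~\ref{lem:lock} gives $\Theta^N(1-P)\leq CP_-$. By \eqref{eq:shift},
\[
\Theta^n(P_-)=2^{-n}\sum_{u\in\cG_n}P_{u^{-1}A_-}\leq2^{-n}.
\]
Hence $\varepsilon_n=\|\Theta^n(1-P)\|^{1/2}\leq C2^{-n/2}$. Put $\beta_n=\|\Theta^n(1)\|^{1/2}$. For a bounded operator $y$ we have $y-PyP=(1-P)y+Py(1-P)$. The Cauchy--Schwarz inequality for completely positive maps therefore yields
\begin{equation}\label{eq:corner}
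\|\Theta^n(y)\|\leq\beta_n^2\|PyP\|+2\varepsilon_n\beta_n\|y\|.
\end{equation}
For $y=\Theta(1)-1$ we have $PyP=0$ by \eqref{eq:shift}. So $\|\Theta^{n+1}(1)-\Theta^n(1)\|\leq2\varepsilon_n\beta_n\|y\|$, which implies $\beta_{n+1}\leq\beta_n+\varepsilon_n\|y\|$. It follows that $\beta=\sup_n\beta_n$ is finite, and then that $\Theta^n(1)$ converges in norm to a positive $h_+\in\cA$. As $\tau(T_u^*T_u)=1$ for all $u$, we have $\tau(h_+)=1$.

\smallskip\noindent\textbf{Step 2}. \emph{For $x\in\cA$, the sequence $P\Theta^m(x)P$ converges in norm to a multiple of $P$.}
Since $\|\Theta^m\|\leq\beta^2$, we may assume that $x\in\cH$. By \eqref{eq:Ts}, $x$ is a finite sum $\sum_g\lambda(g)f_g$, where each $f_g$ is a polynomial in indicator functions of half-spaces.

For $\omega\in\{1,2\}^\NN$ put $u_m(\omega)=g_{\omega_1}\dotsm g_{\omega_m}$ and $K_m(\omega)=u_m(\omega)A_+$. These half-spaces decrease strictly with $m$, and $K_m(\omega)^c\subset u_{m+1}(\omega)A_-$. So they form a chain by \ref{Pa}. Different $\omega$ give different ends. By Lemma~\ref{lem:ends}, all but finitely many $\omega$ have the following property: for large $m$ we have $gK_m(\omega)\cap K_m(\omega)=\emptyset$ for every $g\neq e$ with $f_g\neq0$. Moreover, for every $\omega$ and large $m$, the function $f_e$ is constant on $K_m(\omega)$, say with value $f(\omega)$. Thus, for all but finitely many $\omega$,
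\[
P_{K_m(\omega)}xP_{K_m(\omega)}=f(\omega)P_{K_m(\omega)}\qquad\text{for large }m.
\]
Integrating with respect to the uniform Bernoulli measure, we obtain from \eqref{eq:shift} that
\[
P\Theta^m(x)P=\int\lambda(u_m(\omega))^*P_{K_m(\omega)}xP_{K_m(\omega)}\lambda(u_m(\omega))\,\mathrm d\omega .
\]
The integrand has norm at most $\|x\|$, and for almost every $\omega$ it eventually equals $f(\omega)P$. The claim follows by dominated convergence. We write the limit as $\psi_+(x)P$. Clearly $\psi_+$ is a state.

\smallskip\noindent\textbf{Step 3}. \emph{Conclusion.}
Applying \eqref{eq:corner} to $y=\Theta^m(x)-\psi_+(x)1$ gives
\[
\|\Theta^{n+m}(x)-\psi_+(x)\Theta^n(1)\|\leq\beta^2\|P\Theta^m(x)P-\psi_+(x)P\|+2\varepsilon_n\beta(\beta^2+1)\|x\|.
\]
The right-hand side tends to zero as $m,n\to\infty$.
\end{proof}

We write $h=h_+$ from now on.

\begin{corollary}\label{cor:trace}
We have $\psi_-(x)=\tau(hx)$ for all $x\in\cA$. Every bounded tracial functional $\varphi$ on $\cA$ satisfies
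\[
\varphi(hx)=\varphi(h_-)\,\tau(hx)\qquad\text{for all }x\in\cA.
\]
\end{corollary}
\begin{proof}
The trace property gives $\varphi(\Theta_+^n(1)x)=\varphi(\Theta_-^n(x))$. In the limit, $\varphi(hx)=\varphi(h_-)\psi_-(x)$. The case $\varphi=\tau$ identifies $\psi_-$.
\end{proof}

The corollary controls the ideal generated by $h$, and the next estimate controls the quotient. Let $Q_k$ be the projection onto $\ell^2(\{w\mid|w|\geq k\})$.

\begin{proposition}\label{prop:spheres}
There are constants $C$ and $R$ such that, for all $k\in\NN$,
\[
\sum_{|w|=k}T_w^*T_w\leq C\Bigl(Q_{k-R}+\sum_{|v|\leq k+R}T_v^*hT_v\Bigr).
\]
\end{proposition}
\begin{proof}
The operators $T_u$ are invertible, so there is $c>0$ with $\|T_u\xi\|\geq c\|\xi\|$ for all $u\in\cG_N\cup\cG_{N+1}$ and all $\xi\in\ell^2(W)$. Suppose that $P_-\xi=0$. For $u\in\cG_N$, the vector $T_u\xi$ lies in $\ell^2(A_+)$ by Lemma~\ref{lem:lock}, and the $T_{g_i}$ map this space isometrically into itself. Hence $\|T_u\xi\|\geq c\|\xi\|$ for all $u\in\cG_n$ with $n\geq N$. Averaging the squares and letting $n\to\infty$, we find $\|h^{1/2}\xi\|\geq c\|\xi\|$. For arbitrary $\xi$ this gives
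\[
c\|(1-P_-)\xi\|\leq\|h^{1/2}\xi\|+\|h\|^{1/2}\|P_-\xi\|,
\]
and therefore $1\leq C(h+P_-)$.

For $v\in A_+$ we have $T_v^*P_-T_v=P_{v^{-1}A_-}$ by \eqref{eq:shift}, and all elements of $v^{-1}A_-$ have length at least $|v|$. Using \ref{Pc}, we obtain for every $j$ that
\begin{equation}\label{eq:halfsphere}
\sum_{v\in A_+,\,|v|=j}T_v^*T_v\leq C\Bigl(LQ_j+\sum_{|v|=j}T_v^*hT_v\Bigr).
\end{equation}

It remains to pass from $A_+$ to all of $W$. Put $R=(N+1)l$ and $U=\{y\in W\mid|y|\leq R\}$. Given $w\in W$, choose $i$ with $w\notin g_i^{-1}A_-$ and put $u=g_1^Ng_i$. We have $P_-T_{g_i}\delta_w=0$ by \eqref{eq:shift}. So, by Lemma~\ref{lem:lock}, $T_u\delta_w$ is supported in $A_+\cap Uw$. This means that $T_uT_w=\sum_{v\in A_+\cap Uw}c_vT_v$, where $\sum_v|c_v|^2\leq\|T_u\|^2$. By the Cauchy--Schwarz inequality,
\[
T_w^*T_w\leq c^{-2}(T_uT_w)^*(T_uT_w)\leq C\sum_{v\in A_+\cap Uw}T_v^*T_v.
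\]
Now sum over all $w$ of length $k$. Each $v$ occurs at most $|U|$ times and has length between $k-R$ and $k+R$. So \eqref{eq:halfsphere} finishes the proof.
\end{proof}

\begin{theorem}\label{thm:split}
Let $z_0$ be the central support of $h$ in $\cN$. Then $z_0\cN$ is a ${\rm II}_1$ factor and $1-z_0=\sum_{\pi\in\Delta_2}z_\pi$.
\end{theorem}
\begin{proof}
Let $z\in\cN$ be central. Corollary~\ref{cor:trace}, applied to $\varphi=\tau(z\,\cdot\,)$, shows that $zh=\tau(zh_-)h$. Hence $zz_0=\tau(zh_-)z_0$, and $z_0\cN$ is a finite factor. If it were finite dimensional, then $z_0=z_\pi$ for some $\pi\in\Delta_2$, and we would get the contradiction
\[
1=\tau(z_0h)=\lim_n2^{-n}\sum_{u\in\cG_n}\tau(z_0T_u^*T_u)\leq\lim_n2^{-n}\sum_{w\in W}\|\pi(T_w)\|^2=0.
\]

Put $z_1=1-z_0$ and let $x\in z_1\cN$ with $\|x\|\leq1$. Every $w$ of length at least $k$ satisfies $\delta_w=T_u^*\delta_v$ for some $u$ of length $k$ and some $v$. Since $z_1h=0$, Proposition~\ref{prop:spheres} gives
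\[
\|Q_kx\delta_e\|^2\leq\sum_{|u|=k}\|T_uz_1x\delta_e\|^2\leq\sum_{|u|=k}\|T_uz_1\delta_e\|^2\leq C\|Q_{k-R}z_1\delta_e\|^2.
\]
The middle inequality holds because right multiplication by $x$ is a contraction on $\mathrm L^2(\cN,\tau)$. The last term does not depend on $x$ and tends to zero. As $1-Q_k$ has finite rank, the unit ball of $z_1\cN$ is precompact in $\ell^2(W)$.

A non-zero diffuse summand of $z_1\cN$ would contain a Haar unitary, whose powers are orthogonal vectors of equal length. So $z_1\cN$ is atomic. Being finite, it is a direct sum of full matrix algebras, and Lemma~\ref{lem:discrete} applies.
\end{proof}

\subsection{Homological aspects: counting the discrete series}\label{sec:homological}

We follow the strategy of \cite{OS09}: a contraction with polynomial bounds makes the discrete series orthonormal for the Euler--Poincar\'e pairing, and this pairing has finite rank. Let $C_*(\Sigma)$ be the simplicial chain complex of $\Sigma$ over $\CC$, with its $\ell^1$-norm.

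\begin{lemma}\label{lem:contraction}
There are linear maps $\gamma\colon C_k(\Sigma)\to C_{k+1}(\Sigma)$ with $\partial\gamma+\gamma\partial=\id$ in positive degrees, and a constant $C$, such that the following holds for every simplex $(w,\sigma)$. We have $\|\gamma(w,\sigma)\|_1\leq C(1+|w|)$, and for every simplex $(x,\sigma')$ in the support of $\gamma(w,\sigma)$ there is a prefix $y$ of $w$ with $d(x,y)\leq C$.
\end{lemma}
\begin{proof}
The complex $\Sigma$ is contractible, locally finite and cocompact. So for every $t$ there is $t'$ such that every reduced cycle $z$ supported in a ball of radius $t$ bounds a simplicial chain of norm at most $t'\|z\|_1$, supported in the concentric ball of radius $t'$. We call the latter a filling of $z$.

For a simplex $c=(w,\sigma)$ and an integer $i\geq0$, let $c(i)$ be the point of the geodesic $[e,w]\subset\Sigma$ at distance $\min\{i,d_\Sigma(e,w)\}$ from $e$. It is the projection of $w$ to the closed ball $\Sigma_i$ of radius $i$ about $e$, and this projection does not increase distances. Hence $c(i)$ is at uniformly bounded distance from $c(i+1)$, from $c'(i)$ for every face $c'$ of $c$, and from $c$ itself if $c\subset\Sigma_i$.

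We define chain maps $\phi_i$ by induction on the degree. If $c\subset\Sigma_i$, put $\phi_i(c)=c$. Otherwise, let $\phi_i(c)$ be a vertex nearest to $c(i)$ if $c$ is a vertex, and a filling of $\phi_i(\partial c)$ if it is not. Note that $\phi_0$ vanishes in positive degrees. Next we define maps $\gamma_i$ with $\partial\gamma_i+\gamma_i\partial=\phi_{i+1}-\phi_i$, again by induction. If $c\subset\Sigma_i$, put $\gamma_i(c)=0$. Otherwise let $\gamma_i(c)$ be a filling of the reduced cycle $\phi_{i+1}(c)-\phi_i(c)-\gamma_i(\partial c)$.

Since $\Sigma$ is finite dimensional, these inductions show that $\phi_i(c)$ and $\gamma_i(c)$ have uniformly bounded norm and are supported at uniformly bounded distance from $c(i)$. Put $\gamma=\sum_i\gamma_i$. At most $C(1+|w|)$ terms of $\gamma(c)$ are non-zero, and $\partial\gamma+\gamma\partial=\id-\phi_0$.

It remains to see that every point $p\in[e,w]$ is at bounded distance from a prefix of $w$. Let $(y,\sigma'')$ be the smallest simplex containing $p$. The reflections fixing $p$ are those in $yW_{\sigma''}y^{-1}$, and their walls do not separate $e$ from $y$, because $y\in W^{\sigma''}$. The points $p$ and $y$ lie in a common simplex. So a wall separating $e$ from $y$ strictly separates $e$ from $p$, and by convexity it separates $e$ from $w$. By \eqref{eq:gromov}, $y$ is a prefix of $w$.
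\end{proof}

\begin{proposition}\label{prop:EP}
For $\pi,\pi'\in\Delta_2$ we have
\[
\sum_{k\geq0}(-1)^k\sum_{\sigma\in\cF_k}\dim\Hom_{\cH_\sigma}(V_\pi,V_{\pi'})=\delta_{\pi,\pi'}.
\]
\end{proposition}
\begin{proof}
Fix $\pi$ and write $V=V_\pi$. For a right $\cH$-module $E$, consider the complex
\[
C_k(E)=\bigoplus_{\sigma\in\cF_k}E\otimes_{\cH_\sigma}V.
\]
Its differential is the alternating sum of the maps that omit one member $J_i$ of the flag. These maps are the identity for $i>0$ and the natural quotient map for $i=0$. The construction is additive in $E$. Since the algebras $\cH_\sigma$ generate $\cH$, the homology in degree zero is $E\otimes_\cH V$.

The element $T_w\otimes\pi(T_w)^{-1}\xi$ of $\cH\otimes_{\cH_\sigma}V$ depends only on $\xi$ and the coset $wW_\sigma$. Also $(T_w)_{w\in W^\sigma}$ is a basis of $\cH$ as a right $\cH_\sigma$-module. Hence
\[
C_*(\Sigma)\otimes V\longrightarrow C_*(\cH),\qquad(w,\sigma)\otimes\xi\longmapsto T_w\otimes\pi(T_w)^{-1}\xi\in\cH\otimes_{\cH_\sigma}V
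\]
is an isomorphism of complexes. Write elements of $C_k(\cH)$ as $\xi=\sum_{(w,\sigma)}T_w\otimes\xi_{w,\sigma}$. Then $\gamma\otimes\id$ corresponds to the map
\[
(\tilde\gamma\xi)_{x,\sigma'}=\sum_{(w,\sigma)}\gamma^{x,\sigma'}_{w,\sigma}\,\pi(T_x^{-1}T_w)\,\xi_{w,\sigma},
\]
where $\gamma^{x,\sigma'}_{w,\sigma}$ are the matrix coefficients of $\gamma$.

Suppose that such a coefficient is non-zero, and take $y$ as in Lemma~\ref{lem:contraction}. Then $|x|\leq|w|+C$ and $T_x^{-1}T_w=T_x^{-1}T_yT_{y^{-1}w}$. We always have $T_{vs}=T_vT_s^{\pm1}$ and $T_{sv}=T_s^{\pm1}T_v$. So both $T_x^{-1}T_y$ and $T_{y^{-1}w}T_{x^{-1}w}^{-1}$ are products of $d(x,y)$ factors $T_s^{\pm1}$. It follows that $\|\pi(T_x^{-1}T_w)\|\leq C\|\pi(T_{x^{-1}w})\|$. As $\pi\in\Delta_2$, the Cauchy--Schwarz inequality gives
\[
\|(\tilde\gamma\xi)_{x,\sigma'}\|^2\leq C\sum_{(w,\sigma)}|\gamma^{x,\sigma'}_{w,\sigma}|^2\,\|\xi_{w,\sigma}\|^2.
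\]
Put $\|\xi\|_{(m)}^2=\sum_{(w,\sigma)}(1+|w|)^{2m}\|\xi_{w,\sigma}\|^2$. Multiplying the last inequality by $(1+|x|)^{2m}$, summing, and using Lemma~\ref{lem:contraction}, we obtain $\|\tilde\gamma\xi\|_{(m)}\leq C_m\|\xi\|_{(m+1)}$ for all $m\in\NN$.

Let $\cS$ be the right $\cH$-module of all $\zeta\in\ell^2(W)$ with $\sum_w(1+|w|)^{2m}|\zeta_w|^2<\infty$ for every $m$. Since $V$ and the $\cH_\sigma$ are finite dimensional, $C_k(\cS)$ is the completion of $C_k(\cH)$ in the norms $\|\cdot\|_{(m)}$, and the differential is continuous. So $\tilde\gamma$ extends to $C_*(\cS)$, which is therefore exact in positive degrees.

Fix a non-zero $\eta\in V_{\pi'}$. By Lemma~\ref{lem:discrete}(ii), the map $f\mapsto(f(\pi'(T_w^*)\eta))_{w\in W}$ embeds the dual right module $V_{\pi'}^*$ into $\cS$. The orthogonal projection of $\ell^2(W)$ onto its image is a right module map, so $V_{\pi'}^*$ is a direct summand of $\cS$. Thus the finite dimensional complex $C_*(V_{\pi'}^*)$ is exact in positive degrees, and its Euler characteristic is $\dim V_{\pi'}^*\otimes_\cH V$. For every unital subalgebra $\cH'\subset\cH$, the dual of $V_{\pi'}^*\otimes_{\cH'}V$ is $\Hom_{\cH'}(V,V_{\pi'})$. So the formula follows from Schur's lemma.
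\end{proof}

\begin{theorem}\label{thm:count}
The set $\Delta_2$ has at most $\kappa(W)-1$ elements.
\end{theorem}
\begin{proof}
Let $\cT$ be the space of restrictions of tracial functionals on $\cH$ to the finite dimensional subspace $\sum_\sigma\cH_\sigma$. Choose one minimal projection in every simple summand of $\cH_\sigma$, and let $\Pi_\sigma$ be the set of these projections. Define a symmetric bilinear form on $\cT$ by
\[
[\varphi,\varphi']=\sum_{k\geq0}(-1)^k\sum_{\sigma\in\cF_k}\sum_{f\in\Pi_\sigma}\varphi(f)\varphi'(f).
\]
For the character of a finite dimensional representation, the numbers $\varphi(f)$ are the multiplicities in its restriction to $\cH_\sigma$. So Proposition~\ref{prop:EP} says that the characters $\chi_\pi=\mathrm{Tr}\circ\pi$, $\pi\in\Delta_2$, are orthonormal. They are thus linearly independent in $\cT$, and $\Delta_2$ is finite.

These characters do not span $\cT$. To see this, consider the one-dimensional representation $\iota\colon T_s\mapsto-q_s^{-1/2}$. It is not in $\Delta_2$, as $|\iota(T_w)|\geq1$ for all $w$. We have $[\iota,\iota]=\sum_k(-1)^k|\cF_k|=1$, because the poset of spherical subsets has a least element. If $\iota=\sum_\pi n_\pi\chi_\pi$ in $\cT$, then the $n_\pi=[\iota,\chi_\pi]$ are integers with $\sum_\pi n_\pi^2=1$. So $\iota=\pm\chi_\pi$ in $\cT$ for some $\pi\in\Delta_2$. Evaluating at $1$ and at all $T_s$ gives $\iota=\pi$, a contradiction.

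It remains to prove $\dim\cT\leq\kappa(W)$. This is a standard consequence of the following two statements, which Marquis proved for arbitrary Coxeter groups \cite[Theorem~A]{Mar21}.
\begin{itemize}
\item Every $w\in W$ can be transformed into an element of minimal length in its conjugacy class by steps $w\mapsto sws$ with $s\in S$ and $|sws|\leq|w|$.
\item Any two elements of minimal length in a conjugacy class are joined by length preserving steps $w\mapsto x^{-1}wx$ in which $|wx|=|w|+|x|$ or $|x^{-1}w|=|x|+|w|$.
\end{itemize}
Let $\varphi$ be a tracial functional vanishing on $T_w$ for one element $w$ of minimal length in each conjugacy class of finite order. In a step of the second kind, $T_w$ and $T_{x^{-1}wx}$ are conjugate in $\cH$. So $\varphi$ vanishes for all elements of minimal length in these classes.

We show by induction on $|w|$ that $\varphi(T_w)=0$ whenever $w\in W_J$ with $J$ spherical. In a step of the first kind with $sws\neq w$, we have $|sw|<|w|$ or $|ws|<|w|$, so $s\in J$. If $|sws|=|w|$, then $\varphi(T_{sws})=\varphi(T_w)$. If $|sws|<|w|$, then $\varphi(T_w)=\varphi(T_{sws})+p_s\varphi(T_{sw})$, which vanishes by induction. Following the steps until the length drops or is minimal, we get $\varphi(T_w)=0$. Hence $\varphi=0$ in $\cT$.
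\end{proof}

\subsection{Proofs of Theorem \ref{thm:A} and Corollary \ref{cor:B}}

The reduction to $r=2$ uses the observation, made in the proof of \cite[Lemma~2.1]{RS}, that the vector of a central element lies in both $\ell^r(W)$ and $\ell^{r'}(W)$.

\begin{proof}[Proof of Theorem \ref{thm:A}]
For $r=2$ the decomposition and the bound are Theorems~\ref{thm:split} and~\ref{thm:count}. In particular, the centre of $\cN$ is spanned by $1$ and the finitely many $z_\pi$. For general $r$ we have $\tilde r\leq2$, so $\Delta_{\tilde r}\subset\Delta_2$ and the bound persists.

Let $\pi\in\Delta_{\tilde r}$. Then $E_\pi\subset\ell^r(W)\cap\ell^{r'}(W)$. If $(e_i)$ is an orthonormal basis of $E_\pi$, the formula $z_\pi=\sum_i\langle\,\cdot\,,e_i\rangle e_i$ defines a bounded idempotent on $\ell^r(W)$ commuting with $\cH$. Let $y\in\mathcal B(\ell^r(W))$ commute with $\cH$. Then $y$ and its adjoint on $\ell^{r'}(W)$ both preserve the isotypic space $E_\pi$. So $y$ preserves the range and the kernel of $z_\pi$, and hence commutes with it. This shows that $z_\pi$ is a central element of $\cN_\qm^r(W)$. The algebra $z_\pi\cN_\qm^r(W)$ acts on $E_\pi\cong V_\pi\otimes V_\pi^*$, contains the left action of $\cH$ and commutes with the right action. It is therefore isomorphic to $\End(V_\pi)$.

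Conversely, let $x\in\cN_\qm^r(W)$ be central and put $\xi=x\delta_e\in\ell^r(W)$. The operator $x$ commutes with both actions of $\cH$, so $T_s\xi=x\delta_s=\xi T_s$ for all $s\in S$. Its transpose satisfies
\[
(x^{\mathrm t}\delta_e)_w=(x\delta_w)_e=(T_w\xi)_e=\xi_{w^{-1}},
\]
so $\xi\in\ell^{r'}(W)$. Hence $\xi\in\ell^{\tilde r}(W)\subset\ell^2(W)$ is a central vector of the $\cN$-bimodule $\mathrm L^2(\cN,\tau)$. Such vectors lie in the $\mathrm L^2$-closure of the centre, so
\[
\xi=c\,\delta_e+\sum_{\pi\in\Delta_2}c_\pi z_\pi\delta_e
\]
for some scalars $c$ and $c_\pi$. The map $\cH\to\bigoplus_{\pi\in\Delta_2}z_\pi\cN$ is surjective. If $c_\pi\neq0$, it follows that $E_\pi\subset\cH(\xi-c\delta_e)\subset\ell^{\tilde r}(W)$, that is, $\pi\in\Delta_{\tilde r}$. The bounded operator $x-c1-\sum_\pi c_\pi z_\pi$ on $\ell^r(W)$ commutes with $\cH$ and annihilates the cyclic vector $\delta_e$, so it vanishes.

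The centre of $\cN_\qm^r(W)$ is thus spanned by $1$ and the $z_\pi$, $\pi\in\Delta_{\tilde r}$. So $M=(1-\sum_{\pi\in\Delta_{\tilde r}}z_\pi)\cN_\qm^r(W)$ has trivial centre. It is infinite dimensional because $\cH$ is. The last assertion of the theorem follows from Lemma~\ref{lem:discrete}(iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
The commutant of $\lambda_{G,B}(G)$ is the Hecke von Neumann algebra of the pair $(G,B)$. It is isomorphic to $\cN_\qm(W)$ for buildings of any type \cite[Theorem~3.14]{RS}. So Theorem~\ref{thm:A} yields the stated decomposition, with $\rho$ a factor representation of type ${\rm II}$. Since $B$ is compact, the matrix coefficients of $\lambda_{G,B}$ vanish at infinity. As $G$ is not compact, the $\rho_\pi$ are infinite dimensional.

Suppose that $\rho(G)''$ has a normal tracial state $\mathrm{tr}$. Then $\mathrm{tr}\circ\rho$ is a continuous class function vanishing at infinity. The set where its modulus is at least $\frac12$ is a compact, conjugation invariant neighbourhood of the identity. As $G$ is transitive on chambers, the elements of this set move all chambers by a bounded distance. By a theorem of Abramenko and Brown \cite{AB09}, only the identity has this property in a thick building of irreducible non-spherical type. So $G$ is discrete and $B$ is finite. But for every $w\in W$, the group $B$ is transitive on the $q_w^{-1}\geq2^{|w|}$ chambers at Weyl distance $w$ from its fixed chamber. This contradiction shows that $\rho$ is of type ${\rm II}_\infty$.
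\end{proof}

\begin{remark}\label{rem:right-angled}
If $m_{st}=\infty$ and $\pi\in\Delta_r$, then $\pi(T_s)$ and $\pi(T_t)$ commute. Indeed, they generate the same unital algebra as two projections, so otherwise they act irreducibly on some plane. On this plane both have determinant $-1$. This gives $\|\pi(T_{(st)^n})\|\geq1$ for all $n$, contradicting summability. For right-angled systems, $\Delta_{\tilde r}$ therefore consists of the characters $T_s\mapsto\varepsilon_sq_s^{\varepsilon_s/2}$, $\varepsilon\in\{-1,1\}^S$, whose values on the basis $(T_w)$ are $\tilde r$-summable. This is the index set in \cite[Theorem~A]{RS}.
\end{remark}

\begin{example}\label{ex:sharp}
Let $W_0$ be a finite Coxeter group of rank at least two and order $n$. Then $W=W_0*\langle t\rangle$, with $t^2=e$, is of indefinite type. Put $q_s=1$ for the generators of $W_0$ and choose $q_t<\frac1{n-1}$. Every irreducible unitary representation of $W_0$ extends to a representation $\pi$ of $\cH$ with $\pi(T_t)=q_t^{1/2}$. Sorting the elements of $W$ by the number of letters $t$, we find
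\[
\sum_{w\in W}\|\pi(T_w)\|^2=n+n^2\sum_{k\geq1}(n-1)^{k-1}q_t^k<\infty.
\]
This produces $\kappa(W_0)=\kappa(W)-1$ elements of $\Delta_2$. So the bound in Theorem~\ref{thm:A} is attained, and $\cN_\qm(W)\cong M\oplus\CC[W_0]$. For this free product the decomposition can also be read off from Dykema's results \cite{Dyk93}.
\end{example}

\section{Simplicity and uniqueness of the trace}\label{sec:simplicity}

The results of Section~\ref{sec:analytic} were proved inside $\cA$, and Theorem~\ref{thm:C} follows from them quickly. The necessity of the growth condition is known \cite{CKL21}. We include its short proof.

\begin{proof}[Proof of Theorem \ref{thm:C}]
Assume (iii). We first show that the closed ideal $I\subset\cA$ generated by $h$ equals $\cA$. Replacing $Q_{k-R}$ by $1$ in Proposition~\ref{prop:spheres}, and using $T_w^*T_w\geq q_w1$, we obtain the inequality
\[
\Bigl(\sum_{|w|=k}q_w\Bigr)1\leq C\Bigl(1+\sum_{|v|\leq k+R}T_v^*hT_v\Bigr)
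\]
in $\cA$. If $\cA/I\neq0$, its image in the quotient shows that $\sum_{|w|=k}q_w\leq C$ for all $k$, contrary to (iii). So $I=\cA$.

Let $\varphi$ be a tracial state on $\cA$. By Corollary~\ref{cor:trace}, the tracial functional $\varphi-\varphi(h_-)\tau$ vanishes on $h\cA$, and hence on $I=\cA$. Evaluation at $1$ gives $\varphi=\tau$. This proves (ii).

Let $J\neq0$ be a closed ideal of $\cA$. If $\psi_-=\tau(h\,\cdot\,)$ vanished on $J$, then $\tau$ would vanish on $IJ=J$, contradicting faithfulness. So there is $x\in J$ with $\psi_-(x)\neq0$. The maps $\Theta_\pm$ preserve $J$, so Theorem~\ref{thm:average} gives $h_-\in J$. Moreover, $\psi_+(y)=\lim_n\tau(\Theta_+^n(y))=\tau(h_-y)$ for all $y\in\cA$. In particular $\psi_+(h_-)=\tau(h_-^2)>0$. Applying Theorem~\ref{thm:average} once more, we get $h\in J$, and thus $J=\cA$. This proves (i).

Now assume that (iii) fails. For $0<t<1$, the vector $\eta_t=\sum_wt^{|w|}q_w^{1/2}\delta_w$ lies in $\ell^2(W)$. If $|sw|>|w|$, then $T_s-q_s^{1/2}$ annihilates $\delta_w+q_s^{1/2}\delta_{sw}$. Splitting $W$ into the pairs $\{w,sw\}$, we find
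\[
\|(T_s-q_s^{1/2})\eta_t\|\leq C(1-t)\|\eta_t\|\qquad\text{for all }s\in S.
\]
As $t\to1$, the states defined by the unit vectors $\eta_t/\|\eta_t\|$ therefore converge to a multiplicative state on $\cA$ with $T_s\mapsto q_s^{1/2}$. It is a tracial state different from $\tau$, and its kernel is a non-zero proper ideal. So both (i) and (ii) fail.
\end{proof}

\begin{remark}
When (iii) fails, Corollary~\ref{cor:trace} still shows that every tracial state on $\cA$ is a multiple of $\tau$ on $I$. The arguments above do not determine the quotient $\cA/I$, and we leave open whether it is always finite dimensional.
\end{remark}

\end{document}
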